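# Multivariate Quadratic Trapdoor Functions from Standard Assumptions with an Application to Entropy Approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study trapdoor functions whose public key is a system of quadratic polynomials over $\mathbb F_2$, evaluated at a uniformly random point. Such functions have been proposed since the 1980s, but their security has rested on assumptions specific to each design. We construct one from any lossy trapdoor function with polynomial-size formulas, and hence from each of the decisional Diffie–Hellman, decisional composite residuosity and learning with errors assumptions. The trapdoor recovers the entire input except with negligible probability, and each output bit can be made to depend on three input bits. Degree two and locality three are both optimal. Earlier methods give degree three and locality four under these assumptions. As an application, we show that approximating Shannon entropy is as hard for quadratic maps as for cubic maps.

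*MSC 2020*: 94A60, 68Q17, 94A29

## 1 Introduction

The basic object of multivariate public-key cryptography is a quadratic map that is hard to invert on a random input and easy to invert with a trapdoor. The usual design hides an easily invertible map behind secret linear changes of variables, as in Matsumoto and Imai (1988) and the hidden field equations of Patarin (1996). One then assumes that the hidden structure does not help an attacker. This assumption has failed repeatedly (Patarin, 1995; Faugère and Joux, 2003; Beullens, 2022). It is a long-standing problem to find a quadratic trapdoor function whose security follows from a standard assumption. To our knowledge, none has been based on a number-theoretic or lattice assumption.

We give such a construction, together with two related results. First, we convert any lossy trapdoor function with polynomial-size formulas into a quadratic trapdoor function over $\mathbb F_2$. A loss of one bit suffices, and the reduction preserves the attacker's advantage up to a negligible term. Second, we show that the known method for obtaining degree three cannot be continued to degree two, even if small errors are allowed. That method requires the auxiliary variables of each gadget to be determined by the gadget's input and output. We instead recover the auxiliary variables of many copies jointly, from a nearly minimal number of linear equations. Third, we determine the complexity of approximating the entropy of a quadratic map.

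The last question comes from Dvir et al. (2011). They proved that additive approximation of Shannon entropy for cubic maps over $\mathbb F_2$ is complete for statistical zero knowledge with a logspace verifier and simulator. They left the quadratic case open. We reduce the cubic problem to the quadratic one in deterministic polynomial time.

Earlier security proofs for quadratic systems come from two directions. One starts from assumptions about polynomial equations. Sakumoto et al. (2011) base identification on random quadratic systems, with no trapdoor involved. Huang et al. (2012) base encryption on a new assumption about quadratic systems with small coefficients and small solutions, and Albrecht et al. (2014) attack their proposed parameters. The other direction starts from decoding problems, where a product of two random bits can serve as noise. Applebaum et al. (2006, 2009) use these problems to obtain one-way functions and pseudorandom generators of degree two. Those constructions depend on the form of the decoding problem.

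The nearest predecessor of our work is the compiler of Applebaum et al. (2006), which builds on the randomizing polynomials of Ishai and Kushilevitz (2000, 2002). It gives trapdoor functions of degree three and locality four, and it is our first step. Ishai and Kushilevitz (2000) showed that perfectly private encodings of degree two exist only for very special functions. We therefore allow a small leak and measure it in entropy. A related phenomenon occurs for additive encodings, which Halevi et al. (2023) rule out in Euclidean distance and Bitansky et al. (2025) construct in statistical distance. Our other tools are the lossiness argument of Peikert and Waters (2011) and the source polarization of Arıkan (2010).

Section 2 states the assumptions and lowers the degree to two. Section 3 makes the resulting map invertible and establishes its security. Section 4 gives the instantiations, Section 5 treats entropy approximation, and Section 6 lists what remains open. The proofs are in the appendices.

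### Notation

We write $\mathbb F=\mathbb F_2$. A map is quadratic, or cubic, if all its coordinates have degree at most two, or three. Its locality is the largest number of input bits on which one output bit depends. Logarithms have base two. Shannon entropy, mutual information and total variation distance are denoted by $H$, $I$ and $\mathrm{TV}$, and $H_b$ is the binary entropy function. The security parameter is $\kappa$. *Efficient* means probabilistic polynomial time, and *negligible* means $\kappa^{-\omega(1)}$. For $u=(a,b,c,d)\in\mathbb F^4$ we put
$$T(u)=abc+d .$$

## 2 Lossy Functions and Degree Reduction

**Definition 1.** A *quadratic trapdoor function* consists of an efficient key generator and a deterministic polynomial-time inverter. On input $1^\kappa$, the generator outputs a trapdoor and the coefficients of a quadratic map $P:\mathbb F^n\to\mathbb F^m$. The following must hold for a random key and a uniform $z\in\mathbb F^n$.

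(a) Given the trapdoor and $P(z)$, the inverter returns $z$ except with negligible probability.

(b) Given $P$ and $P(z)$, every efficient algorithm finds a preimage of $P(z)$ with only negligible probability.

Our starting point is a lossy trapdoor function in the sense of Peikert and Waters (2011).

**Assumption 1 (Lossiness).** There are two efficient generators, called injective and lossy, that output descriptions of functions $f:\mathbb F^k\to\mathbb F^{k'}$.

(a) The injective generator also outputs a trapdoor. Except with negligible probability over the key, a deterministic polynomial-time algorithm uses it to recover every $x$ from $f(x)$.

(b) Except with negligible probability, a lossy $f$ takes at most $2^{k-1}$ values.

(c) The two distributions of $f$ are computationally indistinguishable.

**Assumption 2 (Formula size).** From the description of $f$, one can compute in polynomial time a formula over $\{\wedge,\vee,\neg\}$ for each output bit.

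Assumption 2 restricts only the evaluation of $f$, after arbitrary polynomial-time preprocessing of the public key. It allows us to pass to a cubic normal form. Lemma 1 in Appendix A constructs affine maps $u_1,\dots,u_S:\mathbb F^K\to\mathbb F^4$, with $k\le K\le S$, such that
$$g(X)=\big(T(u_1(X)),\dots,T(u_S(X))\big),\qquad X=(x,\rho)\in\mathbb F^k\times\mathbb F^{K-k},\tag{1}$$
has the following properties. The value $f(x)$ can be computed from $g(X)$, and $X$ can be computed from $x$ and $g(X)$. Moreover, for uniform $X$,
$$H(X\mid g(X))=k-H(f(x)).\tag{2}$$

It would now be natural to replace each copy of $T$ by a quadratic map whose output reveals only $T(u)$, and whose auxiliary variables are determined by $u$ and that output. No such map exists.

**Proposition 1.** *There is an absolute constant $\epsilon_0>0$ with the following property. Let $E(u,\omega)$ be a quadratic map that is injective in $\omega$ for each $u\in\mathbb F^4$, and let $D_u$ be its law for uniform $\omega$. Then there are $u,u'$ with*
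$$\big|\mathrm{TV}(D_u,D_{u'})-\mathbb 1\{T(u)\ne T(u')\}\big|>\epsilon_0 .$$

We therefore give up injectivity for the moment and make use of fibres of unequal size. The polynomial
$$Q(v)=v_1v_2+v_3v_4+v_3+v_4$$
takes the value $0$ at six points of $\mathbb F^4$ and the value $1$ at ten. It also satisfies $Q(a,b,w,0)=ab+w$. For an integer $h\ge1$, let $\omega=(w,r_1,\dots,r_h,s_1,\dots,s_h)$ with $w\in\mathbb F$ and $r_j,s_j\in\mathbb F^4$. Define
$$q_h(u,\omega)=\Big(Q(r_1),\dots,Q(r_h),\; wc+d+\sum_{j=1}^h\big\langle s_j,\,r_j+(a,b,w,0)\big\rangle\Big).\tag{3}$$
This map is quadratic in $(u,\omega)$.

The bit $w$ is a guess for $ab$. The last output is masked unless every $r_j$ equals $(a,b,w,0)$. In that event, the first $h$ outputs are all zero if the guess is right and all one if it is wrong. The two cases are equally likely. However, the first is concealed among $6^h$ tuples $(r_j)$ and the second among $10^h$ tuples. A suitable number of repetitions detects the first case and almost entirely misses the second.

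Given $\kappa\ge1$ and $\eta\in(0,1/4]$, let $h$ be the least integer with $3\kappa S(3/5)^h\le\eta$. Put
$$M=8\kappa\cdot96^h,\qquad L=SM(8h+1).\tag{4}$$
Both $L$ and $2^h$ are polynomial in $\kappa S/\eta$. For $R=(\omega_{ij})\in\mathbb F^L$, define the quadratic map
$$E(X,R)=\big(q_h(u_i(X),\omega_{ij})\big)_{i\le S,\;j\le M}.\tag{5}$$

**Theorem 1.** *Let $g$ have the form (1). Let $X$ and $R$ be independent and uniform, and put $Y=E(X,R)$.*

*(a) A deterministic polynomial-time algorithm recovers each coordinate of $g(X)$ from $Y$ with error probability at most $e^{-\kappa}$.*

*(b) $I(X;Y\mid g(X))\le\eta$.*

*(c) The conditional law of each bit of $R$, given $X$, $Y$ and the preceding bits of $R$, can be computed exactly in polynomial time.*

With the trapdoor for $f$, part (a) yields $X$. It does not yield $R$, which makes up almost all of the input. Part (c) will allow us to recover $R$ as well.

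## 3 The Trapdoor Function

### 3.1 Construction

We append linear equations in $R$, which leaves the degree unchanged. There must be enough equations to determine $R$ once $X$ and $Y$ are known. Any surplus may reveal information about $X$, and a lossy key hides only one bit. We thus need compression to within a fraction of a bit per copy of $E$, with a polynomial-time decoder.

The next theorem provides this. It is a form of polar source coding (Arıkan, 2010) with polynomial gap to the entropy (Hassani et al., 2014; Guruswami and Xia, 2015), combined with outer codes as in Trifonov and Semenov (2011). We include a proof because our source varies with $\kappa$.

**Theorem 2.** *Let $(R,W)$ be a finite random pair with $R\in\mathbb F^L$. Suppose that in time $\tau$ one can sample $(R,W)$ and compute any of the probabilities $\Pr(R_i=1\mid W,R_1,\dots,R_{i-1})$ as an exact fraction. Then a randomized algorithm outputs an integer $t$ with*
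$$256\kappa L^4\le t\le\mathrm{poly}(L,\kappa),$$
*a binary matrix $A$ with $tL$ columns, and a deterministic decoder. Both the algorithm and the decoder run in time $\mathrm{poly}(\tau,L,\kappa)$. With probability at least $1-2tLe^{-2\kappa}$, the following hold.*

*(a) $A$ has at most $t\,(H(R\mid W)+1/4)$ rows.*

*(b) If $(\mathbf R,\mathbf W)$ consists of $t$ independent copies of $(R,W)$, the decoder recovers $\mathbf R$ from $(A\mathbf R,\mathbf W)$ except with probability $tLe^{-2\kappa}$.*

**Key generation.** Draw an injective key $f$ with its trapdoor. Form $g$ by Lemma 1, and form $E$ by (5) with $\eta=1/4$. Apply Theorem 2 with $W=(X,Y)$, as Theorem 1(c) permits. The public map is
$$P(\mathbf X,\mathbf R)=\big(E(X^{(1)},R^{(1)}),\dots,E(X^{(t)},R^{(t)}),\;A\mathbf R\big).\tag{6}$$
It is quadratic in $n=t(K+L)$ variables. Its construction uses only the public description of $f$, so it applies equally to a lossy key.

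**Inversion.** In each of the $t$ copies, decode $g(X)$ from $Y$ and compute $f(x)$. Use the trapdoor to find $x$, and then compute $X$. Finally, recover $\mathbf R$ with the decoder of Theorem 2.

### 3.2 Correctness and security

**Theorem 3.** *Under Assumptions 1 and 2, the map (6) is a quadratic trapdoor function. More precisely:*

*(a) For an injective key, inversion returns the entire input except with negligible probability.*

*(b) For a lossy key, except with negligible probability over key generation, there is a set of at most $2^{n-t/4}$ outputs that contains $P(z)$ for all but an $e^{-\kappa}$ fraction of inputs $z$.*

*(c) An algorithm that finds a preimage of $P(z)$ with probability $\epsilon$ yields a distinguisher for the two modes of $f$ whose advantage is at least $\epsilon$ minus a negligible term. The distinguisher calls the algorithm once and otherwise runs in polynomial time.*

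The exponent in part (b) comes from dividing the one lost bit into quarters. In each copy, degree reduction leaks at most a quarter of a bit, and the surplus equations cost at most another quarter. A third quarter covers the passage from entropy to a typical set. The last quarter remains hidden.

**Remark 1.** Theorem 3 is a feasibility result. Already $M$ is of order $\kappa(\kappa S)^{\log96/\log(5/3)}$, where the exponent is just below $9$, so the keys are far too large for practical use. The theorem makes no claim about uniformly random quadratic systems or about existing multivariate schemes.

### 3.3 Locality and encryption

**Corollary 1.** *Under Assumptions 1 and 2, there exist:*

*(a) a quadratic trapdoor function of locality three;*

*(b) a semantically secure public-key encryption scheme in which encryption is quadratic in the message and the uniform coins, and decryption recovers both except with negligible probability.*

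Neither parameter in part (a) can be lowered. Affine maps are inverted by Gaussian elimination, and inverting a map of locality two is an instance of 2-SAT.

## 4 Instantiations

We check Assumption 2 for three known lossy trapdoor functions. By Beame et al. (1986), iterated integer products and division with remainder have logarithmic-depth circuits that can be constructed in polynomial time. Such circuits unfold into polynomial-size formulas.

**Decisional Diffie–Hellman (DDH).** Let $\zeta$ generate a subgroup of prime order $p$ in the multiplicative group of a prime field, and put $k=\lceil\log p\rceil+1$. The key is $(\zeta^{G_{ij}})$, where $G$ is a random $k\times k$ matrix over $\mathbb Z_p$ that is either invertible or of rank one. The function is
$$f(x)_i=\prod_j\big(\zeta^{G_{ij}}\big)^{x_j},\qquad x\in\{0,1\}^k.$$
It satisfies Assumption 1 under DDH (Freeman et al., 2013). Each coordinate is a modular product of public numbers selected by the bits of $x$, so Assumption 2 holds.

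**Decisional composite residuosity (DCR).** The DCR-based lossy function of Freeman et al. (2013) raises a public number $c$ to the power $x$, modulo a fixed power of an RSA modulus. Once the numbers $c^{2^j}$ are precomputed, this is again a product selected by the bits of $x$.

**Learning with errors (LWE).** The LWE-based lossy function of Peikert and Waters (2011) multiplies a binary vector by a public matrix modulo an integer. It satisfies Assumption 1 for the LWE parameters given there. Evaluation consists of iterated addition and modular reduction.

**Corollary 2.** *Each of these three assumptions implies a quadratic trapdoor function over $\mathbb F_2$ of locality three.*

## 5 Application to Entropy Approximation

For a polynomial map $p$, write $H(p)$ for the entropy of its output on a uniform input. The degree reduction (5) shifts this entropy by a known amount, up to a small error. No computational assumption is needed here.

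**Theorem 4.** *Given a cubic map $p$ over $\mathbb F_2$ and a rational $\eta\in(0,1/4]$, one can compute a quadratic map $E$ and a rational number $c$ such that*
$$|H(E)-H(p)-c|\le2\eta .$$
*The computation is deterministic and takes time polynomial in $1/\eta$ and the size of $p$.*

Taking independent copies of a map multiplies its entropy by the number of copies, so all constant additive accuracies are equivalent. Theorem 4 therefore makes the quadratic and cubic approximation problems equivalent in polynomial time. Dvir et al. (2011) proved that approximating $H(p)$ to within an additive constant, for cubic $p$ over $\mathbb F_2$, is complete for $\mathbf{SZKP}_{\mathbf L}$. This is the class of problems with statistical zero-knowledge proofs whose honest verifier and simulator run in logarithmic space. The same completeness now holds for quadratic maps.

## 6 Conclusion

Quadratic trapdoor functions exist under each of the DDH, DCR and LWE assumptions, with optimal locality. The construction lowers the degree at a small cost in entropy and then restores invertibility by linear compression. Three questions remain. Our inverter may fail on a negligible fraction of inputs, and we do not know how to make $P$ injective everywhere. Our security proof uses lossiness and does not cover arbitrary trapdoor functions. Finally, hash-and-sign signatures require a map that can be inverted on uniform targets, which (6) does not provide.

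## Appendix A Lemmas

The first lemma is due to Ishai and Kushilevitz (2002) and Applebaum et al. (2006). We give the argument to exhibit the reconstruction property.

**Lemma 1.** *From formulas for $f$, one can construct in polynomial time a map $g$ of the form (1), with $k\le K\le S$, such that:*

*(i) $f(x)$ is computable from $g(x,\rho)$ in polynomial time;*

*(ii) $\rho$ is computable from $x$ and $g(x,\rho)$ in polynomial time;*

*(iii) for uniform $\rho$, the law of $g(x,\rho)$ depends only on $f(x)$.*

*In particular, (2) holds.*

*Proof.* Treat the output bits of $f$ separately, with independent auxiliary variables. Convert a formula into a branching program on topologically ordered vertices $0,\dots,\ell$, with source $0$ and accepting vertex $\ell$. Add the identity to its adjacency matrix, and delete the first column and the last row. The resulting $\ell\times\ell$ matrix $J(x)$ is affine in $x$, has ones on the subdiagonal, and has zeros below it. Its determinant counts accepting paths modulo two, so it equals the output bit.

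Let $G_1$ range over the upper unitriangular matrices. Let $G_2$ range over those that differ from the identity only in the last column. The action $J\mapsto G_1JG_2$ preserves the shape and the determinant. Row operations clear the entries above the subdiagonal in the first $\ell-1$ columns. Column operations then clear the last column except for its top entry, which is the determinant. There are therefore exactly two orbits.

There are $2^{\ell(\ell+1)/2}$ matrices of this shape and half as many pairs $(G_1,G_2)$. The action on each orbit is thus simply transitive. The pair taking one given matrix to another is found by performing the elimination on both. Hence the cubic map $(x,G_1,G_2)\mapsto G_1J(x)G_2$ satisfies (i)–(iii).

Next, write each nonzero coordinate as a sum of monomials $\mu_1+\dots+\mu_p$, and replace it by
$$\big(\mu_j+\sigma_{j-1}+\sigma_j\big)_{j=1}^p,\qquad \sigma_0=\sigma_p=0,\tag{7}$$
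where $\sigma_1,\dots,\sigma_{p-1}$ are new variables. With the old variables fixed, (7) is an affine bijection onto the vectors whose sum is the original coordinate. Properties (i)–(iii) are preserved. Each new coordinate is $T$ applied to four affine forms, with constant factors where needed. Appending zero coordinates ensures $S\ge K$.

Finally, properties (i), (iii) and (ii), in this order, give
$$H(g(X))=H(f(x))+H(g(X)\mid f(x))=H(f(x))+H(g(X)\mid x)=H(f(x))+K-k .$$
Subtracting this from $H(X)=K$ proves (2). ∎

**Lemma 2.** *Let $\pi$ be the law of $h$ independent bits, each equal to $0$ with probability $6/16$. For fixed $u=(a,b,c,d)$ and uniform $\omega$, the output $(\gamma,y)=q_h(u,\omega)$ has law*
$$D_u(\gamma,y)=\frac{\pi(\gamma)}2+\frac{(-1)^{y+T(u)}}{4\cdot16^h}\Big(\mathbb 1\{\gamma=0^h\}+(-1)^c\,\mathbb 1\{\gamma=1^h\}\Big).\tag{8}$$

*Proof.* The vector $\gamma$ has law $\pi$. Condition on $w$ and $r_1,\dots,r_h$. If some $r_j\ne(a,b,w,0)$, then $s_j$ makes $y$ uniform. Otherwise put $e=ab+w$. Then $\gamma=e^h$ and $y=wc+d=T(u)+ec$. For each $e\in\mathbb F$, this exceptional event has probability $16^{-h}/2$. The identity
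$$\mathbb 1\{y=T(u)+ec\}=\tfrac12+\tfrac12(-1)^{y+T(u)+ec}$$
now gives (8). ∎

For the last lemma, consider a bit $U$ with side information $V$. Put
$$\theta=\mathbb E[(-1)^U\mid V],\qquad Z(U\mid V)=\mathbb E\sqrt{1-\theta^2},\qquad \phi(z)=\sqrt{z(1-z)}.$$
The best guess of $U$ from $V$ has error probability $\mathrm{err}(U\mid V)=\mathbb E(1-|\theta|)/2$. We shall use
$$2\,\mathrm{err}(U\mid V)\le Z(U\mid V),\qquad 1-H(U\mid V)\le\mathbb E\theta^2\le2\big(1-Z(U\mid V)\big).\tag{9}$$
These follow from $1-|\theta|\le\sqrt{1-\theta^2}\le1-\theta^2/2$ and $H_b(p)\ge4p(1-p)$.

The *polar transform* of $N=2^\nu$ bits is the following invertible linear map. For $\nu=0$ it is the identity. For $\nu\ge1$, transform the two halves into $U'$ and $U''$, and set $U_{2j-1}=U'_j+U''_j$ and $U_{2j}=U''_j$. The potential-function argument below follows Hassani et al. (2014) and Guruswami and Xia (2015).

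**Lemma 3.** *There is an absolute constant $\lambda<1$ with the following property. Apply the polar transform to $N=2^\nu$ independent copies of a bit with side information, obtaining $U_1,\dots,U_N$. Let $V_j$ consist of all the side information and $U_1,\dots,U_{j-1}$. Then*
$$\frac1N\sum_{j=1}^N\phi\big(Z(U_j\mid V_j)\big)\le\frac{\lambda^\nu}2 .$$
*The law of $U_j$ given $V_j$ can be computed in polynomial time from $U_1,\dots,U_{j-1}$ and the $N$ original values of $\theta$, given as fractions.*

*Proof.* Consider independent copies $(U',V')$ and $(U'',V'')$ with common parameter $Z$. Define
$$Z^-=Z(U'+U''\mid V',V''),\qquad Z^+=Z(U''\mid V',V'',U'+U'').$$
The formula $Z=2\sum_v\sqrt{\Pr(U=0,V=v)\Pr(U=1,V=v)}$ gives $Z^+=Z^2$.

With $\alpha=\sqrt{1-\theta'^2}$ and $\beta=\sqrt{1-\theta''^2}$, we have
$$Z^-=\mathbb E\sqrt{\alpha^2+\beta^2-\alpha^2\beta^2}.$$
The integrand is at most $\alpha+\beta-\alpha\beta$, because the squares differ by $2\alpha\beta(1-\alpha)(1-\beta)$. It is also convex in each argument. Independence and Jensen's inequality give
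$$Z\le\sqrt{2Z^2-Z^4}\le Z^-\le Z(2-Z).$$
It follows that $1-Z^-\le(1-Z^2)^2/(1+Z)$. Therefore
$$\phi(Z^+)=\phi(Z)\sqrt{Z(1+Z)},\qquad \phi(Z^-)\le\phi(Z)\sqrt{(2-Z)(1-Z^2)}.$$

The two radicands sum to $2-Z^2(1-Z)$. The average of their square roots is thus below one for $0<Z<1$, and it equals $1/\sqrt2$ at both endpoints. By compactness it is bounded by a rational constant $\lambda<1$.

In the polar transform, $(U_1,\dots,U_{2j-2})$ carries the same information as the first $j-1$ entries of $U'$ and $U''$. Indices $2j-1$ and $2j$ are therefore exactly the two cases above. Induction and $\phi\le1/2$ prove the bound.

The conditional means in the two cases are
$$\theta'\theta''\qquad\text{and}\qquad\frac{\theta''+(-1)^{U'+U''}\theta'}{1+(-1)^{U'+U''}\theta'\theta''}.$$
Computing one final value takes $N-1$ such operations. At each of the $\nu$ levels, the bit length of the fractions at most doubles, up to an additive constant. The computation is therefore polynomial. ∎

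## Appendix B Proofs of Main Results

**Proof of Proposition 1.** We adapt the Fourier argument of Ishai and Kushilevitz (2000). Let $\mathcal F$ be the finite set of functions on $\mathbb F^4$ of the form $\mathbb 1_{\mathcal A}(-1)^{q_0}$, where $\mathcal A$ is a nonempty affine subspace and $q_0$ is quadratic.

For any quadratic polynomial $q(u,\omega)$, the function $u\mapsto\sum_\omega(-1)^{q(u,\omega)}$ is a multiple of an element of $\mathcal F$. To see this, suppose $q$ contains $\omega_1\omega_2$. Write $q=(\omega_1+\ell_1)(\omega_2+\ell_2)+q'$, where $\ell_1,\ell_2$ are affine and $q'$ is quadratic in the other variables. Summing over $\omega_1,\omega_2$ gives $2(-1)^{q'}$. After repeating this step, the polynomial has the form $q_0(u)+\sum_i\omega_i\ell_i(u)$. The remaining sum imposes the affine conditions $\ell_i(u)=0$.

By injectivity, the laws $D_u$ are uniform on sets of a common size $s$. Hence
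$$\Gamma(u,u'):=1-\mathrm{TV}(D_u,D_{u'})=s\sum_yD_u(y)D_{u'}(y).$$
By Parseval's identity, $\Gamma$ is a nonnegative combination of the matrices $\varphi\varphi^\top$ with $\varphi\in\mathcal F$.

Let $\psi=(-1)^T$, which is orthogonal to the constant function $\mathbf 1$. Let $\Pi$ be the orthogonal projection onto the complement of $\mathrm{span}(\mathbf 1,\psi)$. If $\varphi\in\mathcal F$ and $\Pi\varphi=0$, then $\varphi$ is a function of $T$. The fibres of $T$ are not affine and $T$ is not quadratic, so $\varphi=\pm\mathbf 1$. In that case $\langle\psi,\varphi\rangle=0$.

Since $\mathcal F$ is finite, there is an absolute constant $C$ with $\langle\psi,\varphi\rangle^2\le C\|\Pi\varphi\|^2$ for all $\varphi\in\mathcal F$. Consequently
$$\psi^\top\Gamma\psi\le C\operatorname{tr}(\Pi\Gamma).$$
For the matrix $\Gamma_0(u,u')=\mathbb 1\{T(u)=T(u')\}$, the left side is $128$ and the right side is $0$. The inequality therefore fails on a fixed neighbourhood of $\Gamma_0$. ∎

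**Proof of Theorem 1.** (a) Fix $X$ and a coordinate $i$, and write $u=u_i(X)$. Among the $M$ corresponding outputs, take the majority value of $y$ over those with $\gamma=0^h$, with ties resolved as $0$. Put
$$\xi=\mathbb 1\{\gamma=0^h\}(-1)^{y+T(u)},\qquad \pi_0=(6/16)^h,\qquad\beta=6^{-h}/2 .$$
By (8), $\Pr(\xi=\pm1)=\pi_0(1\pm\beta)/2$. With $\vartheta=\sqrt{(1-\beta)/(1+\beta)}<1$, we obtain
$$\mathbb E\,\vartheta^{\xi}=1-\pi_0+\pi_0\sqrt{1-\beta^2}\le1-\frac{\pi_0\beta^2}2=1-\frac1{8\cdot96^h}.$$
An error requires the sum of $M$ independent copies of $\xi$ to be nonpositive. By Markov's inequality and (4), this has probability at most $(\mathbb E\vartheta^\xi)^M\le e^{-\kappa}$.

(b) Delete the term containing $\mathbb 1\{\gamma=1^h\}$ from (8). The result is a strictly positive probability law $D^*_{T(u)}$ that depends only on $T(u)$. Moreover,
$$\chi^2\big(D_u\,\|\,D^*_{T(u)}\big)=2\cdot\frac{(4\cdot16^h)^{-2}}{(10/16)^h/2}=\frac1{4\cdot160^h}.$$
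The mutual information $I(X;Y\mid g(X))$ is at most the expected relative entropy of the law of $Y$ given $X$ with respect to any law that depends only on $g(X)$. Choose the product of the laws $D^*$. Given $X$, the $SM$ components of $Y$ are independent, and relative entropy is at most $\chi^2\log e$. Hence
$$I(X;Y\mid g(X))\le\frac{SM\log e}{4\cdot160^h}\le3\kappa S(3/5)^h\le\eta .$$

(c) Given $X$ and $Y$, the blocks $\omega_{ij}$ are independent. Each is uniform on the solutions of $q_h(u_i(X),\omega)=Y_{ij}$. We enumerate its $2^{8h+1}$ possible values, which are polynomially many, and count the solutions that agree with the bits already given. ∎

**Proof of Theorem 2.** Let $\delta$ be the largest power of $1/2$ below one with
$$L\big(\sqrt\delta+5\delta\log(4\kappa/\delta^2)\big)\le1/4.\tag{10}$$
Then $16L^2\le1/\delta=O(L^2\log^2(4\kappa))$. Let $N=2^\nu$ be the least power of two with $\lambda^\nu\le\delta$. Let $B=2^b-1$ be the least number of that form with $B\ge\kappa/\delta^2$, so that $b\le\log(4\kappa/\delta^2)$. The integer $t=NB$ lies in the stated range.

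Divide the $t$ copies into $B$ blocks of $N$ copies. Within a block, apply the polar transform to the $N$ copies of $R_i$, for each $i\le L$. Call the results $U_{i1},\dots,U_{iN}$. Let $V_{ij}$ consist of the block's copies of $(W,R_1,\dots,R_{i-1})$, together with $U_{i1},\dots,U_{i,j-1}$. The chain rule gives
$$\sum_{i,j}H(U_{ij}\mid V_{ij})=N\,H(R\mid W).\tag{11}$$

By Lemma 3, the best guess of $U_{ij}$ from $V_{ij}$ is computable in polynomial time. Estimate its error probability $p_{ij}$ from $B$ independently sampled blocks. Call $(i,j)$ *easy* if the estimate is at most $2\delta$, and *hard* otherwise. By Hoeffding's inequality, all estimates are within $\delta$ of their targets except with probability $2LNe^{-2\kappa}$. Assume from now on that they are. Easy indices then have $p_{ij}\le3\delta$, and hard indices have $p_{ij}>\delta$.

Put $D=\lceil4\delta B\rceil\le5\delta B$, and note that $2D+1\le B$. The binary BCH code of length $B$ and designed distance $2D+1$ has at most $Db$ parity checks. An error vector of weight at most $D$ can be recovered from its syndrome in polynomial time (MacWilliams and Sloane, 1977, Chapter 9).

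We now define $A$. For each hard index, it outputs the $B$ values of $U_{ij}$. For each easy index, it outputs their BCH syndrome. All these outputs are linear in $\mathbf R$.

(a) At a hard index, (9) gives $Z_{ij}:=Z(U_{ij}\mid V_{ij})>2\delta$, and hence
$$1-H(U_{ij}\mid V_{ij})\le2\sqrt{1-Z_{ij}}\le\frac{2\phi(Z_{ij})}{\sqrt{2\delta}} .$$
Lemma 3 gives $\sum_{i,j}\phi(Z_{ij})\le LN\delta/2$. Together with (11), this bounds the number of hard indices by $NH(R\mid W)+LN\sqrt\delta$. There are at most $LN$ easy indices. By (10), the number of rows of $A$ is at most
$$t\big(H(R\mid W)+L\sqrt\delta+5L\delta b\big)\le t\big(H(R\mid W)+1/4\big).$$

(b) Decode the indices in lexicographic order, treating all blocks together. If the earlier indices are correct, then $V_{ij}$ is known in every block. At a hard index, read the values directly. At an easy index, make the best guess in each block and correct the guesses using the syndrome.

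When the guesses use the true $V_{ij}$, their errors are independent across blocks and have probability at most $3\delta$. More than $D$ errors occur with probability at most $e^{-2\delta^2B}\le e^{-2\kappa}$. If this happens at no easy index, induction shows that every $U_{ij}$ is decoded correctly. Inverting the polar transforms then gives $\mathbf R$. A union bound over the $LN\le tL$ indices completes the proof. ∎

**Proof of Theorem 3.** The quantities $S$, $L$ and $t$ are polynomial in $\kappa$. Key generation and inversion therefore run in polynomial time, and the conclusions of Theorem 2 fail with only negligible probability.

(a) Condition on those conclusions and on a key satisfying Assumption 1(a). By Theorem 1(a), all $t$ values $g(X)$ are decoded correctly except with probability $tSe^{-\kappa}$. Lemma 1 and the trapdoor then give $\mathbf X$, so the decoder receives the correct side information. The total failure probability is at most $tSe^{-\kappa}+tLe^{-2\kappa}$, which is negligible.

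(b) Condition on the conclusions of Theorem 2 and on a key satisfying Assumption 1(b). By (2), $H(X\mid g(X))\ge1$. Theorem 1(b) gives
$$H(X\mid Y)\ge H(X\mid g(X))-I(X;Y\mid g(X))\ge3/4 .$$
Since $Y$ is a function of the $K+L$ uniform bits $(X,R)$,
$$H(Y)+H(R\mid X,Y)=K+L-H(X\mid Y)\le K+L-3/4.\tag{12}$$

Let $p_Y$ be the mass function of $Y$. The variable $-\log p_Y(Y)$ lies in $[0,K+L]\subseteq[0,2L]$. Call $(y_1,\dots,y_t)$ *typical* if
$$\sum_{j=1}^t-\log p_Y(y_j)\le t\big(H(Y)+1/4\big).$$
There are at most $2^{t(H(Y)+1/4)}$ typical sequences. By Hoeffding's inequality, the actual sequence is typical except with probability $\exp(-t/(32L^2))\le e^{-\kappa}$.

By Theorem 2(a), $A\mathbf R$ takes at most $2^{t(H(R\mid X,Y)+1/4)}$ values. In view of (12), the number of outputs of $P$ with a typical first part is at most $2^{t(K+L-1/4)}=2^{n-t/4}$.

(c) For a fixed injective key, the deterministic inverter recovers at most one element of each fibre of $P$. It therefore fails on at least half of the inputs whose fibre has two or more elements. By part (a), a uniform $z$ is the only preimage of $P(z)$ except with negligible probability. An algorithm that finds some preimage with probability $\epsilon$ thus returns $z$ itself with probability at least $\epsilon$ minus a negligible term.

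For a lossy key satisfying part (b), fix the algorithm's coins. It returns one candidate for each output in the set of part (b). Its probability of returning $z$ is therefore at most $2^{-t/4}+e^{-\kappa}$, whatever its running time.

Given $f$, the distinguisher constructs $P$, samples $z$, and runs the algorithm on $(P,P(z))$. It answers "injective" exactly when the result equals $z$. The two bounds give the stated advantage. By Assumption 1(c), $\epsilon$ is negligible for every efficient algorithm. ∎

**Proof of Corollary 1.** (a) We use the locality construction of Applebaum et al. (2006). Write each nonzero coordinate of $P$ as a sum of monomials $\mu_1+\dots+\mu_p$. Replace it by
$$\big(\mu_j+\alpha_j,\;\;\sigma_{j-1}+\alpha_j+\sigma_j\big)_{j=1}^p,\qquad\sigma_0=\sigma_p=0,$$
where the $\alpha_j$ and $\sigma_1,\dots,\sigma_{p-1}$ are new variables. Each new coordinate is quadratic and depends on at most three variables.

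For fixed $z$, this is an affine bijection from the new variables onto the vectors whose sum is the original coordinate. The inverter can therefore compute $P(z)$, recover $z$, and solve for the new variables. Conversely, the new output can be sampled exactly from $P(z)$, and each of its preimages contains a preimage of $P(z)$. One-wayness is thus preserved.

(b) Add a uniform $\kappa\times n$ matrix $C$ to the public key. Encrypt $\mu\in\mathbb F^\kappa$ as $(P(z),\,Cz+\mu)$ with $z$ uniform. By Theorem 3(a), decryption recovers $z$ and then $\mu$.

For security, Assumption 1(c) allows us to switch to a lossy key. By Theorem 3(b), the fibre containing $z$ has at least $2^{3t/16}$ elements except with probability $e^{-\kappa}+2^{-t/16}$. Given $P(z)$, the input is uniform on this fibre. The leftover hash lemma (Håstad et al., 1999) states that, for $z$ uniform on a set of size $s$, the pair $(C,Cz)$ is within total variation distance $\tfrac12\sqrt{2^\kappa/s}$ of uniform. Since $t\ge256\kappa$, this distance is negligible, and the ciphertext hides $\mu$. ∎

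**Proof of Corollary 2.** Apply Corollary 1(a) to the three functions of Section 4. ∎

**Proof of Theorem 4.** The case $p=0$ is trivial. Otherwise apply the splitting (7) to $p$. This gives a map $g$ of the form (1) with $H(g)=H(p)+c_0$, where $c_0$ is the number of new variables. Choose a positive integer $\kappa=O(\log(S/\eta))$ with $S\,H_b(e^{-\kappa})\le\eta$, and define $E$ by (5).

Changing $u$ in (8) only exchanges the two masses at $\gamma=0^h$, the two masses at $\gamma=1^h$, or both pairs. All the laws $D_u$ therefore have the same entropy $H_*$, and $H(Y\mid X)=SMH_*$. The chain rule gives
$$H(E)=H(Y\mid X)+I(X;Y)=SMH_*+H(g)-H(g(X)\mid Y)+I(X;Y\mid g(X)).$$
The last term lies in $[0,\eta]$ by Theorem 1(b). Theorem 1(a) and Fano's inequality, applied to each coordinate, give
$$0\le H(g(X)\mid Y)\le S\,H_b(e^{-\kappa})\le\eta .$$
Hence $|H(E)-H(p)-c_0-SMH_*|\le\eta$. The law (8) has polynomially many explicit rational masses, so we can compute in polynomial time a rational number $c$ within $\eta$ of $c_0+SMH_*$. ∎
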